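\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\sech}{\operatorname{sech}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Breaking of small solutions]{Small smooth solutions of a surface wave Boussinesq system break in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Saut, Wang and Xu put forward the conjecture that, in one space dimension, the lifespan $T_\epsilon$ of a solution of a Boussinesq system is either infinite or of order $1/\epsilon$. We disprove it for the systems with $c=d=0$ and $-b/20\le a<0$, which include models of pure gravity waves. There are Schwartz data, arbitrarily small in any Sobolev norm, whose solution keeps a small amplitude and develops an infinite slope in finite time. The data giving global solutions form a nowhere dense set, although $\epsilon T_\epsilon\to\infty$ for every smooth datum.
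\end{abstract}

\section{Introduction}

The one-dimensional $(a,b,c,d)$ Boussinesq systems
\begin{equation}\label{abcd}
\left\{\begin{aligned}
&\eta_t+u_x+\epsilon\,[(\eta u)_x+a u_{xxx}-b\eta_{xxt}]=0,\\
&u_t+\eta_x+\epsilon\,[uu_x+c\eta_{xxx}-d u_{xxt}]=0
\end{aligned}\right.
\end{equation}
describe long waves of small amplitude on a layer of water of constant depth \cite{BCS1,BCL}. Here $\eta$ is the elevation, $u$ is a horizontal velocity, and $\epsilon$ measures both nonlinearity and dispersion. Without surface tension one has $a+b+c+d=1/3$.

Comparing \eqref{abcd} with the water wave equations requires a lifespan $T_\epsilon\gtrsim1/\epsilon$. This bound is proved for nearly all well-posed members of the family in \cite{SX,MSZ,Bu,SWX}. The concluding section of \cite{SWX} asks what the true lifespan is. It suggests that, in one dimension and for data without cavitation, either $T_\epsilon=\infty$ or $T_\epsilon=O(1/\epsilon)$. Behind this conjecture lies a basic question: if dispersion carries a small smooth solution past the hyperbolic time, does the solution exist forever?

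We answer both in the negative for the systems
\begin{equation}\label{range}
c=d=0,\qquad b>0,\qquad -b/20\le a<0 .
\end{equation}
They belong to case (6) of the list in \cite[Section 2]{SWX}, and they include the pure gravity models with $-1/57\le a<0$, $b=1/3-a$. Every smooth solution lives much longer than $1/\epsilon$ when $\epsilon$ is small, and yet the generic one has a finite lifespan.

The mechanism is the following. At high frequency the system is quasilinear hyperbolic, with characteristic speeds close to $\pm\gamma$, where $\gamma^2=-a/b$. There is also one finite wavenumber $\mu$ whose group velocity equals $\gamma$, and under \eqref{range} the Schr\"odinger equation for envelopes at this wavenumber is focusing. An envelope soliton of amplitude $\theta$ and width $1/\theta$ can therefore travel along with the characteristics. Its Sobolev norms are of order $\theta^{1/2}$, and it raises the mean speed of the characteristics by an amount of order $\theta^2$. If its own speed is tuned to that accuracy, the characteristics accumulate on its front at an exponential rate of order $\theta^3$. A ripple placed there, whose size may be any power of $\theta$, is compressed until it breaks.

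The main work is to follow the soliton for a time $\theta^{-3}|\log\theta|$, well beyond the Schr\"odinger time $\theta^{-2}$, while the ripple grows by a large power of $1/\theta$. No conserved energy is available, since $b\ne d$.

Several ideas come from earlier work. The Riccati equations are those of Lax \cite{Lax}, and the normal form is in the manner of Shatah \cite{Sh}. The correction of quadratic functionals by division on the resonant set follows Ifrim and Tataru \cite{IT}. We use the local smoothing estimates of Kenig, Ponce and Vega \cite{KPV1,KPV2} and the coercivity inequality of Weinstein \cite{We}. The fact that low modes can create an effective transport which drives energy to high frequencies was used on the circle in \cite{MM,LMMT} to obtain growth of Sobolev norms. The picture of a pulse acting as a horizon for shorter waves is familiar in optics \cite{Ph}.

Section 2 reviews what is known and states the results. Section 3 describes the structure of the system. Section 4 contains the a priori estimates at bounded frequencies, and Section 5 proves that the solution breaks. The statements on generic data and on small $\epsilon$ are proved in Section 6.

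\medskip
\noindent{\bf Notations.} We write $U=(\eta,u)$. The norms of $L^p(\R)$ and $H^s(\R)$ are $|\cdot|_p$ and $\|\cdot\|_s$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ scalar product. We set $D=-i\partial_x$ and $K=(1-\partial_x^2)^{-1}$. The projections $P_{\le\Lambda}$ and $P_{>\Lambda}$ are sharp Fourier cutoffs.

\section{A review of known lifespans and the main results}

Global existence is known for the classical system $a=b=c=0$, $d>0$ \cite{Sc,Am}, and for small data in the Hamiltonian cases $b=d>0$, $a\le0$, $c<0$ \cite{BCS2}. Dispersive estimates improve the existence time for the system $b=c=d=0$, $a<0$ \cite{ST}. In the opposite direction, there is numerical evidence of blow-up for large data \cite{BC}, and a scenario of singularity formation is given in \cite{BG}. For scalar nonlocal models, the classical breaking criteria require a steep initial slope \cite{CE}. We know of no earlier example of a one-dimensional system \eqref{abcd} with a finite lifespan that is large compared with $1/\epsilon$.

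Throughout the paper we assume \eqref{range}. We denote by $T_\epsilon(U_0)$ the maximal forward existence time of the smooth solution with datum $U_0$.

\begin{theorem}\label{T1}
Let $\epsilon>0$ and $s\ge2$. There is a constant $C$ such that, for every small $\theta>0$, some Schwartz datum $U_0^\theta$ satisfies
\[
\|U_0^\theta\|_s\le C\theta^{1/2},\qquad
C^{-1}\theta^{-3}|\log\theta|\le T_\epsilon(U^\theta_0)\le C\theta^{-3}|\log\theta| .
\]
On its interval of existence the solution obeys $|U(t)|_\infty\le C\theta$, while $|U_x(t)|_\infty$ is unbounded.
\end{theorem}

\begin{theorem}\label{T2}
{\rm (i)} For every $\epsilon>0$ and $3\le s\le\infty$, the set of $U_0\in H^s(\R)^2$ with $T_\epsilon(U_0)=\infty$ is nowhere dense.

{\rm (ii)} For every $U_0\in H^\infty(\R)^2$, one has $\epsilon\,T_\epsilon(U_0)\to\infty$ as $\epsilon\to0$.
\end{theorem}

Baire's theorem then gives the counterexample to the conjecture. The non-cavitation condition $\inf(1+\epsilon\eta_0)>0$ holds automatically for small $\epsilon$.

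\begin{corollary}
For all $U_0$ in a dense $G_\delta$ subset of $H^\infty(\R)^2$, the lifespan $T_\epsilon(U_0)$ is finite for every rational $\epsilon>0$, and $\epsilon\,T_\epsilon(U_0)\to\infty$ as $\epsilon\to0$.
\end{corollary}

\section{The structure of the system}

\subsection{Riemann invariants}
Multiplying $U$ by $\epsilon$ and dividing $t,x$ by $\sqrt{\epsilon b}$, we reduce \eqref{abcd} to
\begin{equation}\label{sys}
\eta_t+\gamma^2u_x=F,\qquad u_t+\eta_x+uu_x=0,\qquad
F=-\partial_xK\big((1-\gamma^2)u+\eta u\big),
\end{equation}
with $0<\gamma^2=-a/b\le1/20$. This is a symmetrizable hyperbolic system with a smoothing source. By the classical theory \cite{Ma}, it is locally well-posed in $H^s$ for $s\ge2$, and a solution can be continued as long as it is bounded in $W^{1,\infty}$.

Put $\varrho=(u^2+4\gamma^2)^{1/2}$ and $\lambda_\pm(u)=(u\pm\varrho)/2$. Define $D_\pm=\partial_t+\lambda_\pm\partial_x$ and
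\[
w_\pm=\eta+\int_0^u\lambda_\pm,\quad
h_\pm=\exp\Big(\pm\int_0^u\frac{\lambda_\pm'}{\varrho}\Big),\quad
g_\pm=\frac{\lambda_\pm'}{\varrho h_\pm}>0,\quad
q_\pm=\pm h_\pm\partial_xw_\pm .
\]
Then $D_\pm w_\pm=F$, $D_\pm u=-\partial_xw_\mp$ and $\varrho u_x=\partial_x(w_+-w_-)$. It follows that
\begin{equation}\label{ric}
D_\pm q_\pm=-g_\pm q_\pm^2\pm h_\pm F_x,\qquad
\partial_x\lambda_\pm=g_\pm q_\pm+D_\pm\log h_\pm .
\end{equation}

\begin{lemma}\label{crit}
For each $A>0$ there is $B(A)$ with the following property. If $|U(t_0)|_\infty\le A$ and $\min_\pm\inf q_\pm(t_0)<-B(A)$, then the solution ceases to exist before time $t_0+1$. Until it does, $|U(t)|_\infty\le C(A)|U(t_0)|_\infty$.
\end{lemma}

\begin{proof}
Since $F_x=(1-K)((1-\gamma^2)u+\eta u)$, we have $|F|_\infty+|F_x|_\infty\lesssim|U|_\infty+|U|_\infty^2$. The map $U\mapsto(w_+,w_-)$ is a diffeomorphism of $\R^2$. The equations $D_\pm w_\pm=F$ therefore give the bound on $U$ for a time $\tau(A)\le1$. During that time $D_\pm q_\pm\le-C^{-1}q_\pm^2+C$ with $C=C(A)$. If $B(A)$ is large, this forces blow-up within time $\tau(A)$.
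\end{proof}

\subsection{Linear waves}
The phase velocity and the frequency of linear waves are
\[
p(\xi)=\Big(\frac{1+\gamma^2\xi^2}{1+\xi^2}\Big)^{1/2},\qquad\omega(\xi)=\xi p(\xi).
\]
The function $p$ decreases from $1$ to $\gamma$ on $[0,\infty)$, one has $0<\omega'<1$ for $\xi\ne0$, and
\[
\omega'-\gamma=\frac{(p-\gamma)(p-\gamma\xi^2)}{p\,(1+\xi^2)} .
\]
Hence $\omega'=\gamma$ at exactly one $\mu>0$, and $\omega''(\mu)<0$. With $z=\mu^2$ we have
\begin{equation}\label{z}
p(\mu)=\gamma z,\qquad\gamma^{-2}=z^3+z^2-z=1+(z-1)(z+1)^2 .
\end{equation}
In particular $\gamma^{-2}\ge20$ implies $z>5/2$.

Until the end of Section 5 we use the coordinate $y=x-\gamma t$ and the unknowns $r^\pm=\frac12(u\pm p(D)^{-1}\eta)$. A \emph{mode} is a pair $\m=(\sigma,\xi)$, with branch $\sigma=\pm$, and we write
\[
-\m=(\sigma,-\xi),\qquad\Omega(\m)=\sigma\omega(\xi)-\gamma\xi,\qquad\m_*=(+,\mu).
\]
The group velocity $\Omega'$ vanishes only at $\pm\m_*$. We measure the distance to these two modes by $\delta(+,\xi)=\min(||\xi|-\mu|,1)$ and $\delta(-,\xi)=1$. Their harmonics are not resonant: for integers $j\neq0$,
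\begin{equation}\label{harm}
\Omega(\sigma,j\mu)-j\Omega(\m_*)=j\mu\,(\sigma p(j\mu)-p(\mu))\ne0
\quad\text{unless }(\sigma,j\mu)=\pm\m_* .
\end{equation}

\begin{lemma}\label{three}
Let $\xi_1+\xi_2+\xi_3=0$, the $\xi_i$ not being all zero. Then $\sum\Omega(\m_i)$ vanishes only if one frequency is zero and the other two modes are on the same branch. This zero is simple.
\end{lemma}

\begin{proof}
If no frequency vanishes, say $|\xi_3|=|\xi_1|+|\xi_2|$, the monotonicity of $\omega$ and $p$ shows that $|\omega(\xi_3)|$ lies strictly between the difference and the sum of $|\omega(\xi_1)|$ and $|\omega(\xi_2)|$. If $\xi_1=0$, the sum is $(\sigma_2-\sigma_3)\omega(\xi_2)$. When $\sigma_2=\sigma_3$, its derivative in $\xi_1$ is $\sigma_1-\sigma_2\omega'(\xi_2)\ne0$.
\end{proof}

\subsection{A normal form}
A smooth symmetric symbol $f(\m_1,\dots,\m_k)$ defines the form of degree $k$
\[
f[r](y)=\sum_{\sigma_1,\dots,\sigma_k}\int f\ \prod_i\widehat{r^{\sigma_i}}(\xi_i)\,e^{iy\xi_i}\frac{d\xi_i}{2\pi}.
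\]
If $f$ has two components, indexed by $\sigma$, its \emph{output} mode is $\m=(\sigma,\sum\xi_i)$. On functions with bounded spectrum, $f[r]$ is an average of products of translates of $r$ against a Schwartz weight. H\"older's inequality therefore applies to it as to a product, also in mixed space-time norms.

A symbol is \emph{even} or \emph{odd} if it is real and has that parity under $(\m_i)\mapsto(-\m_i)$. By symmetry, an odd symbol vanishes when its modes can be arranged in opposite pairs and modes of zero frequency. Near a configuration made of equally many copies of $\m_*$ and $-\m_*$, write $\xi_i=\pm\mu+\zeta_i$. Symmetry and oddness then give
\begin{equation}\label{odd}
f=\text{const}\cdot\sum\zeta_i+O(|\zeta|^2).
\end{equation}

System \eqref{sys} reads $\partial_tr+i\Omega(D)r=-i\nn^0[r]$, where $\nn^0$ is quadratic, odd, and divisible by the output frequency. Fix a small $\delta_0>0$, depending only on $\gamma$, and let $\delta_1=10^{-70}\delta_0$.

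\begin{lemma}\label{nf}
There are even symbols $\bb_2,\dots,\bb_5$ such that $v=r+\sum_k\bb_k[r]$ satisfies, as a formal series,
\[
\partial_tv+i\Omega(D)v=-i\sum_{k\ge2}\nn_k[v],
\]
where the symbols $\nn_k$ are odd and have the following properties.
\begin{itemize}
\item[(a)] On the support of $\nn_2$, either both inputs have $\delta\ge\delta_0$, or one input has $|\xi|\le\delta_1$ while the other input and the output are on the $+$ branch.
\item[(b)] Let $3\le k\le5$ and let all inputs have $\delta\le\delta_0$. Then $\nn_k=0$ unless the output is close to $\pm\m_*$, or $k=4$ and the output frequency is close to $0$. In the last case $\nn_4=O(|\zeta|^2)$.
\end{itemize}
On the support of $\bb_2$ one input has $\delta\le2\delta_0$. On the support of $\bb_k$, $k\ge3$, all inputs do.
\end{lemma}

\begin{proof}
Adding $\bb_k$ subtracts $(\Omega(\m)-\sum\Omega(\m_i))\bb_k$ from the term of degree $k$. It leaves lower degrees and parities unchanged. For $k=2$, consider the region excluded by (a). By Lemma \ref{three}, the divisor vanishes there only at zero output frequency, and this zero is cancelled by that of $\nn^0$. We define $\bb_2$ as the quotient, multiplied by a cutoff.

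For $k=3,4,5$ we do the same near the outputs $(\sigma,j\mu)$ covered by \eqref{harm}. For $k=4$ and an output frequency near $0$, the divisor is $(\sigma-\gamma)\sum\zeta_i+O(|\zeta|^2)$. By \eqref{odd}, a locally constant $\bb_4$ removes the linear part of the symbol.
\end{proof}

If $v=(\psi e^{i\mu y}+\text{c.c.},0)$ with $\psi$ independent of $y$, the equation becomes
\[
i\dot\psi=(\Omega(\m_*)+\nu|\psi|^2)\psi+O(|\psi|^4),\qquad \nu=3\nn_3^+(\m_*,\m_*,-\m_*).
\]

\begin{lemma}\label{coef}
One has $\nu>0$. To second order, the mean value of $u$ for this solution is
\[
u_0=-\frac{2z+1}{\gamma(z-1)(z+1)^2}\,|\psi|^2 .
\]
\end{lemma}

\begin{proof}
In the original variables, the solution is a formal periodic travelling wave. Its speed is $p+p_2$, where $p=p(\mu)$ and $\mu p_2=\nu|\psi|^2$. Take $\psi$ real, write $K_j=(1+j^2z)^{-1}$, and let $\eta_j,u_j$ be the amplitudes of the $j$-th harmonics.

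The mean values are given by $-\bb_2$ at zero output, where the divisor is $(\sigma-\omega'(\mu))\xi=(\sigma-\gamma)\xi$. They therefore solve the long wave equations at speed $\gamma$:
\[
-\gamma\eta_0+u_0+2p\psi^2=0,\qquad-\gamma u_0+\eta_0+\psi^2=0 .
\]
Thus $(1-\gamma^2)u_0=-(2p+\gamma)\psi^2$ and $(1-\gamma^2)\eta_0=-(1+2p\gamma)\psi^2$. With \eqref{z} this gives the formula for $u_0$. The second and first harmonics of the travelling wave equations give
\begin{gather*}
\eta_2=pu_2-\tfrac12\psi^2,\qquad u_2=\frac{p\,(1+2K_2)}{2(1-\gamma^2)(K_1-K_2)}\psi^2,\\
2p\,p_2=p(1+K_1)(u_0+u_2)+K_1(\eta_0+\eta_2).
\end{gather*}
Using \eqref{z} again,
\[
\frac{1-\gamma^2}{\gamma^2}\,\frac{2p\,p_2}{\psi^2}
=\frac{z(z+3)(4z+3)}6-\frac{z^2-1}2-3z(z+1)=\frac{4z^3-6z^2-9z+3}{6}.
\]
This is positive for $z\ge5/2$.
\end{proof}

We set $\beta=(|\omega''(\mu)|/\nu)^{1/2}$ and define the envelope solitons
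\[
\mathcal S_{Y,\vartheta}=\big(2\beta\theta\sech(\theta(y-Y))\cos(\mu y+\vartheta),\ 0\big).
\]

\section{Long time estimates at bounded frequencies}

The parameters are chosen in the following order: a large integer $L$, a large frequency $\Lambda$, and a small $\theta$. Let $\ell=\log(1/\theta)$. Constants may depend on $\gamma,L,\Lambda$, except those denoted by $C_0$, which depend only on $\gamma$. The symbols $\lessapprox$ and $\tilde O$ allow the loss of a fixed power of $\ell$. All times are bounded by a number $T\lesssim\theta^{-3}\ell$.

Let $k_0=3L+5$, $N=4k_0$ and $J=30L$. We take $\Lambda\ge100\mu N^{J+1}$ and $\Lambda'=N^{J+3}\Lambda$. From now on $r$ denotes the diagonal variables of $P_{\le\Lambda'}U$, and $v=r+\sum\bb_k[r]$.

Let $\chi_j$ be a smooth even cutoff, equal to $1$ where $\delta\ge100^{-j}\delta_0$ and to $0$ where $\delta\le\frac12100^{-j}\delta_0$. We split
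\[
v=v_c+Z,\qquad Z=\chi_1(D)v,\qquad v_c=(\psi e^{i\mu y}+\text{c.c.},\,0),
\]
where $\psi$ has spectrum near $0$.

\smallskip
\noindent\emph{The data.} For real numbers $\varpi$ and $y_0$ to be chosen later, with $\varpi$ independent of $\theta$, put
\[
v_0=(1-\chi_1(D))\big(2\beta\theta\sech(\theta y)\cos((\mu+\varpi\theta^2)y),\,0\big).
\]
Let $r_0$ be the value at $v_0$ of the inverse of the normal form, truncated at degree $3$. Let $\Gamma$ be a real Schwartz function with spectrum in $1\le|\xi|\le2$ and $\Gamma'(0)=-1$. We take
\begin{equation}\label{data}
U_0^\theta=\big(p(D)(r_0^+-r_0^-),\ r_0^++r_0^-\big)+\big(0,\ \theta^{L+8}\,\Gamma(\theta^{-8}(y-y_0))\big).
\end{equation}
This is a Schwartz function, and $\|U^\theta_0\|_s\lesssim\theta^{1/2}$ if $L\ge8s$. Moreover $|v(0)-v_0|_2\lesssim\theta^{7/2}$, and $v(0)$ has spectrum in $|\xi|\le7\mu$.

\begin{proposition}\label{low}
Assume that the solution exists on $[0,t_*]$, with $t_*\le T$, and that
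\[
\varsigma:=\sup_{[0,t_*]}\|P_{>\Lambda}U\|_1\le\theta^{100}.
\]
If $\theta$ is small, the following estimates hold on $[0,t_*]$.
\begin{itemize}
\item[(i)] $|Z|_2\lessapprox\theta^{13/4}$.
\item[(ii)] $v=\mathcal S_{Y(t),\vartheta(t)}+R$, with $|(\theta+\delta(D))R|_2\le\theta^{9/4}$ and $|Y(t)-\upsilon t|\lessapprox\theta^{-1/2}$. Here $\upsilon=(\omega''(\mu)\varpi+\alpha)\theta^2$, and $\alpha$ depends only on $\gamma$.
\item[(iii)] $|P_{>\Lambda/4}P_{\le4\Lambda}U|_2\lesssim\theta^{3L}+\theta^{-4}\varsigma^2$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1. The bootstrap assumptions.} By continuity we may assume that $|r|_2\le\theta^{1/4}$ and that
\begin{equation}\label{boot}
|Z|_2\le\theta^{25/8},\qquad v=\mathcal S_{Y,\vartheta}+R,\quad|(\theta+\delta(D))R|_2\le\theta^{9/4},\quad|Y|\le\ell^2/\theta ,
\end{equation}
provided we improve these bounds. They hold at $t=0$ with room to spare. The soliton $\mathcal S=\mathcal S_{Y,\vartheta}$ is exponentially small in $1/\theta$ at frequencies away from $\pm\mu$, and we ignore these tails. By Bernstein's inequality,
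\begin{equation}\label{sizes}
\begin{gathered}
|R|_2\le\theta^{5/4},\quad|R|_\infty\lesssim\theta^{7/4},\quad
\|\mathcal S\|_{L^n_yL^\infty_t}\lessapprox\theta^{1-1/n}\quad(n=1,2),\\
|v|_2\lesssim\theta^{1/2},\quad|v|_\infty\lesssim\theta,\quad
|\psi_y|_2\lesssim\theta^{3/2},\quad|\psi_y|_\infty\lesssim\theta^2,\quad|\psi_{yy}|_2\lesssim\theta^{9/4}.
\end{gathered}
\end{equation}
The function $r$ obeys the same bounds as $v$, which improves the assumption on $|r|_2$.

The truncation at $\Lambda'$ adds to the equation for $r$ an error which is $O(\varsigma)$ in $L^2$. At frequencies below $\Lambda'/2$ this error is $O(\varsigma^2)$, since both inputs must then exceed $\Lambda$. Given the supports of the $\bb_k$, we obtain for $k=10$ and for $k=k_0$
\begin{equation}\label{veq}
\begin{gathered}
\partial_tv+i\Omega(D)v=-i\sum_{j=2}^{k}\nn_j[v]+f,\\
|f|_2\lesssim\theta^k+\varsigma,\qquad|P_{\le\Lambda'/4}f|_2\lesssim\theta^k+\varsigma^2 .
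\end{gathered}
\end{equation}
We use $k=10$ in Steps 2 to 4, where $f$ is negligible.

\smallskip
{\bf Step 2. The modes away from $\pm\m_*$.} On $[0,t_*]\times\R$ let
\[
\mathcal X=L^\infty_tL^2_y\cap L^\infty_yL^2_t,\qquad\mathcal Y=L^1_tL^2_y+L^1_yL^2_t .
\]
If $\chi$ is smooth, compactly supported and zero near $\pm\m_*$, then, uniformly in $t_*$,
\begin{equation}\label{kato}
\|\chi(D)v\|_{\mathcal X}\lesssim|\chi(D)v(0)|_2+\|\chi(D)(\partial_t+i\Omega(D))v\|_{\mathcal Y}.
\end{equation}
This is the local smoothing estimate of \cite{KPV1,KPV2}. After a partition of unity, $\Omega$ is a change of variable on the support of $\chi$. The estimate then follows from Plancherel's theorem in $t$, from duality, and from the boundedness of $\int e^{iy\xi}\chi\,(\Omega-\tau-i0)^{-1}d\xi$.

Consider a nonlinear term in which one factor has norm $X$ in $\mathcal X$. If its degree is at least $3$, write two other factors as $\mathcal S+R$. When one of them is $\mathcal S$, the term is $\tilde O(\theta X)$ in $L^1_yL^2_t$. When both are $R$, it is $\tilde O(\theta^{-3}\theta^{7/2}X)$ in $L^1_tL^2_y$. If the term is quadratic and its other factor has $\delta\ge\delta_0$, it is $\tilde O(\theta^{-3}\theta^{25/8}X)$ in $L^1_tL^2_y$. In all these cases
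\begin{equation}\label{gain}
\text{the norm of the term in $\mathcal Y$ is }\ \tilde O(\theta^{1/8}X).
\end{equation}

Let $X_j=\|\chi_j(D)v\|_{\mathcal X}$ for $j\le32$, and apply \eqref{kato} to $\chi_j$. By Lemma \ref{nf}(a), each quadratic term has one input with $\delta\ge\delta_0$ and another on which $\chi_{j+1}=1$. So \eqref{gain} applies to it with $X=X_{j+1}$. It also applies to the higher terms that contain a factor $\chi_{j+1}(D)v$.

In the remaining terms all inputs are so close to $\pm\m_*$ that the outputs near $\pm\m_*$ are removed by $\chi_j$. By Lemma \ref{nf}(b), these terms have degree at least $6$, or degree $4$ with two derivatives on the envelopes. Expand their undifferentiated factors as $\mathcal S+R$. If one of them is $\mathcal S$, the product of all other factors is $O(\theta^{17/4})$ in $L^2_y$ by \eqref{sizes}. The term is then $\tilde O(\theta^{1/2}\theta^{-3/2}\theta^{17/4})$ in $L^1_yL^2_t$. If all of them are $R$, the term is $\tilde O(\theta^4)$ in $L^1_tL^2_y$. Hence
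\[
X_j\lessapprox\theta^{13/4}+\theta^{1/8}X_{j+1}.
\]
Since $X_{32}\lesssim T^{1/2}\theta^{9/4}\le1$, iteration gives
\begin{equation}\label{outer}
X_1+X_2\lessapprox\theta^{13/4}.
\end{equation}
This proves (i) and improves the first bound in \eqref{boot}.

\smallskip
{\bf Step 3. Almost conserved functionals.} Let $m$ be a smooth even weight supported in $\delta\le\delta_0$. We look for
\[
\mathcal E_m=\langle m(D)v,v\rangle+\int(e_3[v]+e_4[v])\,dy
\]
with even symbols $e_3,e_4$. The derivative of $\mathcal E_m$ is $-i$ times a sum of integrals of forms with odd symbols, which matter only on $\sum\xi_i=0$. The choice of $e_k$ adds $\Phi_ke_k$ to the symbol of degree $k$, where $\Phi_k=\sum\Omega(\m_i)$. For $k=3,4$ we use it to cancel this symbol wherever at least $k-1$ modes lie in the support of $1-\chi_1$. There are three cases.
\begin{itemize}
\item The last mode is close to some $(\sigma,j\mu)\neq\pm\m_*$ with $j\ne0$. Then $\Phi_k\ne0$ by \eqref{harm}.
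\item $k=3$ and $\xi_3$ is close to $0$. Then $\Phi_3$ is $\xi_3$ times a nonvanishing function, and the odd symbol vanishes at $\xi_3=0$.
\item $k=4$, with $\m_1,\m_2$ close to $\m_*$ and $\m_3,\m_4$ close to $-\m_*$. Since $\omega''(\mu)\ne0$, $\Phi_4$ is $(\xi_1+\xi_3)(\xi_1+\xi_4)$ times a nonvanishing function. The odd symbol vanishes on both hyperplanes.
\end{itemize}
So smooth $e_3$ and $e_4$ exist, supported near these configurations. Expanding $v=v_c+Z$, we are left with three kinds of terms in $\frac d{dt}\mathcal E_m$.

The first kind has degree at least $3$ and two factors $Z$. Write a third factor as $\mathcal S+R$. By \eqref{sizes} and \eqref{outer}, the time integral is $\tilde O(\theta^{13/2}+\theta^{-3}\theta^{7/4}\theta^{13/2})$.

The second kind has degree at least $5$ and one factor $Z$. If another factor is $\mathcal S$, the time integral is bounded by
\[
\|Z\|_{L^\infty_yL^2_t}\,\|\mathcal S\|_{L^2_yL^\infty_t}\,T^{1/2}\theta^{5/2}\lessapprox\theta^{19/4}.
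\]
If all other factors are $R$, it is smaller.

The third kind has only factors $v_c$. Since the total frequency is zero, it has even degree at least $6$ and equally many modes near $\m_*$ and $-\m_*$. In degree $6$, \eqref{odd} and $\sum\zeta_i=0$ provide two derivatives, which we can place on different factors. Thus these functionals have size $O(\theta^7)$, and replacing one factor by $R$ gains $\theta^{3/4}$. They vanish on $\mathcal S_{Y,\vartheta}$: their value there does not depend on $(Y,\vartheta)$, and their symbols are odd while $\mathcal S_{0,0}$ is an even function. Their time integral is therefore $\tilde O(\theta^{-3}\theta^{7}\theta^{3/4})$. Altogether,
\begin{equation}\label{drift}
|\mathcal E_m(t)-\mathcal E_m(0)|\lessapprox\theta^{19/4}.
\end{equation}

We now evaluate $\mathcal E_m$. The cubic part, and the quartic terms containing $Z$, are $\tilde O(\theta^{19/4})$. In $e_4[v_c]$, replace the symbol by its value at $(\m_*,\m_*,-\m_*,-\m_*)$. The remainder carries a derivative, so its integral differs from its value on $\mathcal S_{0,0}$ by $O(\theta^4\theta^{3/4})$. Hence, up to a term independent of time,
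\begin{equation}\label{eval}
\mathcal E_m=2\langle m(\mu+D)\psi,\psi\rangle+\alpha_m|\psi|_4^4+\tilde O(\theta^{19/4}),
\qquad \alpha_m=6e_4(\m_*,\m_*,-\m_*,-\m_*).
\end{equation}
By \eqref{boot}, $|\psi|_4^4$ varies by $O(\theta^{15/4})$. Taking $m=1$ and $m=\Omega'$ near $\pm\m_*$, we find that
\begin{equation}\label{mass}
|\psi|_2^2\ \text{ and }\ \langle\Omega'(\mu+D)\psi,\psi\rangle\ \text{ vary by }O(\theta^{15/4}).
\end{equation}

Take now $m=(|\xi|-\mu)^2$ near $\pm\m_*$, and let $\Sigma=\zeta_1^2+\zeta_2^2-\zeta_3^2-\zeta_4^2$. Up to $O(|\zeta|^3)$, we have $\Phi_4=\frac12\omega''(\mu)\Sigma$, and the symbol to be cancelled is $-\frac\nu6\Sigma$. The correction $e_3$ does not contribute to it, by Lemma \ref{nf}(a). Thus $\alpha_m=2\nu/\omega''(\mu)=-2\beta^{-2}$.

Write $\psi(y)=\beta\theta\Psi(\theta y)$ and $\mathcal H(\Psi)=|\Psi'|_2^2+|\Psi|_2^2-|\Psi|_4^4$. At $t=0$ we have $\mathcal H(\Psi)=\mathcal H(\sech)+O(\theta^2)$. So \eqref{drift}--\eqref{mass} give
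\[
\mathcal H(\Psi)-\mathcal H(\sech)\lessapprox\theta^{7/4},\qquad|\Psi|_2^2=2+O(\theta^{11/4}).
\]
Weinstein's inequality \cite{We} states that, if $|\Psi|_2^2=2$ and $\Psi$ is close in $H^1$ to the set of functions $e^{i\vartheta}\sech(\cdot-Y)$, then its squared $H^1$ distance to this set is $O(\mathcal H(\Psi)-\mathcal H(\sech))$. Applying it after normalizing the mass, we find that the distance is $\tilde O(\theta^{7/8})$. Together with \eqref{outer}, this gives $|(\theta+\delta(D))R|_2\lessapprox\theta^{19/8}$ for a suitable $(Y,\vartheta)$, which improves \eqref{boot}.

\smallskip
{\bf Step 4. The position of the soliton.} Let $\phi(y)=\ell^2\theta^{-1}\phi_0(\theta y/\ell^2)$, where $\phi_0$ is smooth, odd, constant for large $y$, and equal to the identity on $[-2,2]$. On the support of $1-\phi'$ the soliton is smaller than any power of $\theta$. For $I=\int\phi|\psi|^2$, \eqref{boot} gives
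\[
I=2\beta^2\theta Y+\tilde O(\theta^{3/4}).
\]

The linear part of $\dot I$ is $\langle i[\Omega(\mu+D),\phi]\psi,\psi\rangle$. Its difference with $\langle\Omega'(\mu+D)\psi,\psi\rangle$ involves only $R$, and is $O(|R|_2|(\theta+\delta(D))R|_2)=O(\theta^{7/2})$.

The nonlinear terms containing $Z$ have time integral $\tilde O(\theta^{7/4})$, by the estimates of Step 3 and $|\phi|\lessapprox\theta^{-1}$. The terms $\nn_k[v_c]$ with $k\ge5$ contribute $\tilde O(\theta^4)$ to $\dot I$, and those with $k=2,4$ contribute nothing. In $\nn_3[v_c]$ we expand the symbol at $\zeta=0$. The constant term does not change $|\psi|^2$. The linear terms give a constant multiple of $\int\phi'|\psi|^4$, which equals a constant times $\theta^3$ up to $O(\theta^{15/4})$. The remainder is $\tilde O(\theta^{15/4})$ by \eqref{sizes}.

Finally, at $t=0$,
\[
\langle\Omega'(\mu+D)\psi,\psi\rangle=2\beta^2\theta^3\big(\omega''(\mu)\varpi+\tfrac16\omega'''(\mu)\big)+O(\theta^4).
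\]
With \eqref{mass} we obtain $I(t)=2\beta^2\theta\upsilon t+\tilde O(\theta^{1/2})$. Hence $|Y-\upsilon t|\lessapprox\theta^{-1/2}$ and $|Y|\lesssim\ell/\theta$. This closes the bootstrap and proves (ii).

\smallskip
{\bf Step 5. The spectral gap.} For $0\le j\le J$ let
\[
I_j=\{N^{j-J-1}\Lambda\le|\xi|\le N^{J+1-j}\Lambda\}.
\]
Let $\chi^j$ be a smooth cutoff equal to $1$ on $I_j$, supported in the set obtained by halving the lower endpoint and doubling the upper one. Put $X^j=\|\chi^j(D)v\|_{\mathcal X}$. We apply \eqref{kato} to \eqref{veq} with $k=k_0$, noting that $\chi^j(D)v(0)=0$.

Split each factor smoothly into a part supported in $I_{j-1}$, a lower part and an upper part. Lower parts alone cannot produce an output in the support of $\chi^j$. If a factor lies in $I_{j-1}$, then \eqref{gain} applies with $X=X^{j-1}$, thanks to Lemma \ref{nf}(a). If a factor is an upper part, a second input must exceed $N\Lambda$, and both are $O(\varsigma)$. Thus
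\[
X^j\lessapprox\theta^{1/8}X^{j-1}+\theta^{-3}(\theta^{k_0}+\varsigma^2).
\]
Since $X^0\le1$, we get $X^J\lesssim\theta^{3L}+\theta^{-4}\varsigma^2$.

At frequencies above $7\mu$ one has $r=v-\bb_2[r]$. The last term shifts frequencies by at most $2\mu$ and carries a factor $O(\theta)$. Iterating this identity $k_0$ times proves (iii).
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $U^b=P_{\le\Lambda}U$ and $W=U-U^b$. We work on an interval where Proposition \ref{low} applies. A superscript $b$ indicates a quantity evaluated at $U^b$, and $D^b_\pm=\partial_t+(\lambda_\pm^b-\gamma)\partial_y$.

By (i) and \eqref{veq}, with errors measured in any $C^n$ norm,
\begin{equation}\label{poly}
U^b=\mathcal U[v_c]+O(\theta^{25/8}),\qquad
\partial_tv_c=-i\Omega(D)v_c-i(1-\chi_1(D))\nn_3[v_c]+O(\theta^4).
\end{equation}
Here $\mathcal U$ is a sum of forms of degrees $1,2,3$, whose symbols are even and independent of $L$ and $\Lambda$. We say that a term built from $v_c$ has \emph{harmonic} $j$ if its total frequency is close to $j\mu$.

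\smallskip
{\bf Step 1. The mean motion of the characteristics.} On a term of harmonic $j\ne0$, the linear part of $\partial_t$ multiplies the symbol by a function close to $-ij\Omega(\m_*)\ne0$. Solving degree by degree, we find a sum $\Theta$ of forms in $v_c$ of degrees $1,2,3$ such that
\begin{equation}\label{avg}
D_+^b(y-\Theta)=\mathsf k[v_c]+O(\theta^{25/8})\quad\text{in }C^1 ,
\end{equation}
where $\mathsf k$ is quadratic and has harmonic $0$.

To compute $\mathsf k$ at $\zeta=0$, take $\psi$ constant. We have $\lambda_+-\gamma=u/2+u^2/(8\gamma)+O(u^3)$ and, to first order, $\partial_y\Theta=-\mu u/(2\Omega(\m_*))$. Lemma \ref{coef} then gives
\[
\mathsf k[v_c]=\frac{u_0}2+\frac{|\psi|^2}{4\gamma}+\frac{\mu|\psi|^2}{2\Omega(\m_*)}
=\frac1\gamma\Big(\frac14+\frac{z^2}{2(z-1)(z+1)^2}\Big)|\psi|^2 .
\]
Let $H>0$ be $\beta^2$ times this coefficient, and set
\[
\mathcal V_+=H\theta^2\sech^2(\theta(y-\upsilon t)),\qquad\mathcal V_-=0 .
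\]
By (ii) and Bernstein's inequality,
\[
\mathsf k[v_c]=\mathcal V_++\tilde O(\theta^{5/2}),\qquad
\partial_y\mathsf k[v_c]=\partial_y\mathcal V_++O(\theta^{13/4}).
\]

Differentiating \eqref{avg}, with $\Xi_+=-\log(1-\partial_y\Theta)$, we obtain the case of the $+$ sign in
\begin{equation}\label{jac}
\partial_y\lambda^b_\pm=D^b_\pm\Xi_\pm+\partial_y\mathcal V_\pm+O(\theta^{25/8}),\qquad\Xi_\pm=O(\theta).
\end{equation}
For the $-$ sign we solve \eqref{jac} directly, degree by degree. The divisor is now $\sum(\Omega(\m_i)+2\gamma\xi_i)$, which is nonzero on nonzero harmonics. In degree $2$ and harmonic $0$ it is $\xi_1+\xi_2$ times a nonvanishing function. The symbol to be removed is $i$ times an odd one, so it also vanishes at $\xi_1+\xi_2=0$. The expansions of $\Xi_\pm$ have even symbols.

We now fix the data. Choose $\varpi$ so that $\upsilon=\frac23H\theta^2$. Let $\zeta_0>0$ satisfy $\sech^2\zeta_0=\frac23$, and put $y_0=\zeta_0/\theta$. The point $\zeta_0$ is the inflection point of $\sech^2$. Define
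\[
\kappa=\max|\partial_y\mathcal V_+|=\frac{4H}{3\sqrt3}\,\theta^3,\qquad
t_1=\frac{(L-4)\ell}{2\kappa},\qquad T=t_1+\frac\ell\kappa .
\]
Let $X(t)$ be the $+$ characteristic of $U$ that starts from $y_0$. By \eqref{avg}, the function $\zeta=\theta(X-\Theta(t,X)-\upsilon t)$ satisfies
\[
\dot\zeta=H\theta^3(\sech^2\zeta-\tfrac23)+\tilde O(\theta^{7/2}).
\]
Since $\zeta_0$ is an attracting equilibrium, $\zeta=\zeta_0+\tilde O(\theta^{1/2})$. Therefore
\begin{equation}\label{hor}
\partial_y\mathcal V_+(t,X(t))=-\kappa+O(\theta^{25/8}).
\end{equation}

\smallskip
{\bf Step 2. The equation for the slope of the ripple.} Let $Q_\pm=q_\pm-q_\pm^b$ and $M(t)=\sup_{[0,t]}|Q|_2$. Let $[0,t_*]$ be the largest subinterval of $[0,T]$ on which the solution exists and
\begin{equation}\label{stop}
\|W\|_1\le\theta^{100},\qquad|Q|_\infty\le B_0:=2B(1)+2 .
\end{equation}
These bounds control $U$ in $W^{1,\infty}$, so the solution extends beyond $t_*$.

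We have $Q=\mathcal T\partial_yW+\mathcal T'W+O_{L^2}(\|W\|_1^2)$. Here $\mathcal T$ is a smooth matrix function of $u^b$, with $\mathcal T(0)$ invertible, and $\mathcal T'$ is a matrix linear in $\partial_yU^b$. Since $W$ has spectrum in $|\xi|\ge\Lambda$, the norms $\|W\|_1$ and $|Q|_2$ are comparable. By \eqref{poly},
\begin{equation}\label{high}
|P_{\le\Lambda/2}Q|_2\lesssim\theta^{25/8}|Q|_2 .
\end{equation}
Let $\partial^{-1}$ denote the inverse of $\partial_y$, cut off smoothly below a frequency that depends only on $\gamma$. Then $W=\partial^{-1}\partial_yW$, and hence
\[
W=\mathcal JQ+O_{L^2}(|Q|_2^2),\qquad
\mathcal J=(1+\partial^{-1}\mathcal T^{-1}\mathcal T')^{-1}\partial^{-1}\mathcal T^{-1}.
\]

Outside the gap in (iii), two low frequencies produce an output below $\Lambda$, and a low and a high frequency produce an output above $\Lambda$. So $U^b$ solves \eqref{sys} up to a residual with bounded spectrum and of size $O(\theta^{3L}+\theta^{-4}M^2)$. Since $M\ge|Q(0)|_2\sim\theta^{L+4}$, this is $O(\theta^{90}M)$.

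Subtracting the Riccati equations \eqref{ric} for $U$ and $U^b$ gives
\begin{equation}\label{Qeq}
\big(\partial_t+(\lambda_\pm-\gamma)\partial_y\big)Q_\pm=-2g_\pm^bq_\pm^bQ_\pm-g_\pm Q_\pm^2+\mathcal K_\pm W+\mathcal R_\pm ,
\end{equation}
with $|\mathcal R|_2\lesssim\theta^{90}M$ and $|\mathcal KW|_\infty+|\mathcal R|_\infty\lesssim M$. The linear operator $\mathcal K$ is built from $K$ and from multiplications by smooth functions of $U^b$, its derivatives and $F^b_x$. By \eqref{ric} and \eqref{jac},
\begin{equation}\label{gq}
g^b_\pm q^b_\pm=D^b_\pm(\Xi_\pm-\log h_\pm^b)+\partial_y\mathcal V_\pm+O(\theta^{25/8}).
\end{equation}

\smallskip
{\bf Step 3. The energy estimate.} We claim that, if $\Lambda$ is large enough,
\begin{equation}\label{energy}
M(t)\le C_0\,\theta^{L+4}\exp\Big(\tfrac85\kappa t+C_0\int_0^t|Q|_\infty\Big).
\end{equation}
The linear part of \eqref{Qeq} is $\partial_tQ=\mathcal AQ$, where
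\[
\mathcal A=-\operatorname{diag}\big((\lambda^b_\pm-\gamma)\partial_y+2g^b_\pm q^b_\pm\big)+\mathcal K\mathcal J .
\]
Let $\rho=\operatorname{diag}(e^{3\Xi_\pm}(h^b_\pm)^{-4})$ and $E=\langle(\rho+\mathcal B)Q,Q\rangle$, where the self-adjoint operator $\mathcal B$ is to be found. By \eqref{jac} and \eqref{gq}, the contribution of $\rho$ and of the diagonal part of $\mathcal A$ to $\dot E$ is
\[
\sum_\pm\int\rho_\pm\big(-3\partial_y\mathcal V_\pm+O(\theta^{25/8})\big)Q_\pm^2
\le\big(3\kappa+O(\theta^{25/8})\big)\langle\rho Q,Q\rangle .
\]
The other linear terms are $\langle\mathcal GQ,Q\rangle$, with
\[
\mathcal G=\rho\mathcal K\mathcal J+(\rho\mathcal K\mathcal J)^*+\dot{\mathcal B}+\mathcal B\mathcal A+\mathcal A^*\mathcal B .
\]

We say that an operator has \emph{degree} $k$ and \emph{order} $n$ if it is a form with $k$ inputs $v_c$ and one input $Q$, whose symbol $f(\xi_1,\dots,\xi_k,\xi)$ is smooth in the $\xi_i$, of order $n$ in $\xi$, and independent of $\theta,L,\Lambda$. Such an operator is an average of Fourier multipliers followed by multiplication by $k$ translates of $v_c$. Its norm from $H^n$ to $L^2$ is at most $C_0\theta^k$. Degrees and orders add under composition, and the commutator of two scalar operators gains one order. By \eqref{high}, only the values of the symbols at large $|\xi|$ matter.

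We take for $\mathcal B$ a sum of operators of degrees $0,1,2$ with real symbols, of order $-1$ on the diagonal and $-2$ off the diagonal. By \eqref{poly}, $\mathcal G$ is then a sum of operators of order $-1$, up to an operator of norm $O(\theta^{25/8})$. Their symbols are purely imaginary, because those of $\mathcal A$ and of $\partial_tv_c$ are imaginary and those of $\rho$ are real.

At $U^b=0$ we have $Q_\pm=\partial_y(\gamma u\pm\eta)$, and the system is diagonal in the variables
\[
SQ=\partial_y\big(\gamma u\pm\gamma p(D)^{-1}\eta\big).
\]
Here $S-1$ is a real multiplier of order $-2$. We take $S^*S-1$ as the part of degree $0$ of $\mathcal B$, so that $\mathcal G$ has no part of degree $0$. Conjugation by $S$ preserves the classes above. In the variables $SQ$, adding a term of degree $k$ and symbol $f$ to the entry $(\sigma,\sigma')$ of $\mathcal B$ adds $i\Delta f$ to the part of degree $k$ of $\mathcal G$, where
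\[
\Delta=\Omega\big(\sigma,\xi+\textstyle\sum\xi_i\big)-\Omega(\sigma',\xi)-\sum\Omega(+,\xi_i).
\]
If $\sigma\ne\sigma'$, $\Delta$ is elliptic of order $1$. If $\sigma=\sigma'$ and the harmonic is $j\ne0$, it is close to $j\mu(\sigma\gamma-p(\mu))\ne0$ for large $|\xi|$. We can therefore remove all terms of degrees $1$ and $2$, except the diagonal terms of degree $2$ and harmonic $0$.

At $\xi_1+\xi_2=0$, the symbol of such a term is real, because $\mathcal G$ is self-adjoint. It is also imaginary, so it vanishes. The term thus carries a derivative of $\psi$, and its norm from $H^{-1}$ to $L^2$ is at most $C_0\theta^3$. The same bound holds for the terms of degree at least $3$. With \eqref{high} we conclude that
\[
|\langle\mathcal GQ,Q\rangle|\le\big(C_0\Lambda^{-1}\theta^3+O(\theta^{25/8})\big)|Q|_2^2,\qquad
E=\big(1+O(\theta)\big)|Q|_2^2+E',
\]
where $|E'|\le C_0\Lambda^{-2}|Q|_2^2$.

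It remains to bound the nonlinear terms. In the one containing $(\lambda_\pm-\lambda_\pm^b)\partial_yQ_\pm$ we integrate by parts, using that $\rho$ is diagonal and $\mathcal B$ has order $-1$. Together with $g_\pm Q_\pm^2$, it contributes at most $C_0(|Q|_\infty+|Q|_2)|Q|_2^2$. The other errors contribute $O(\theta^{90}M^2)$. For large $\Lambda$ and small $\theta$ we obtain
\[
\dot E\le\big(\tfrac{31}{10}\kappa+C_0|Q|_\infty\big)E+O(\theta^{90}M^2).
\]
Gronwall's lemma, applied to $\sup_{[0,t]}E$, gives \eqref{energy}.

\smallskip
{\bf Step 4. Breaking.} Put $\tilde Q_\pm=e^{2\Xi_\pm}(h^b_\pm)^{-2}Q_\pm=(1+O(\theta))Q_\pm$. By \eqref{Qeq} and \eqref{gq}, along the characteristics of $U$,
\begin{equation}\label{ode}
\frac{d}{dt}\tilde Q_\pm=\big(-2\partial_y\mathcal V_\pm+O(\theta^{25/8})\big)\tilde Q_\pm-\tilde g_\pm\tilde Q_\pm^2+O(M),
\end{equation}
with $C_0^{-1}\le\tilde g_\pm\le C_0$. Note that $T\theta^{25/8}\to0$. Initially $|Q|_\infty\lesssim\theta^L$ and $\tilde Q_+(0,y_0)=-\gamma\theta^L(1+o(1))$.

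Suppose first that $t\le t_1$ and that $|Q|_\infty\le\theta^{7/2}$ up to time $t$. Then $\int|Q|_\infty=o(1)$, so $M\lesssim\theta^{L+4}e^{8\kappa t/5}$ by \eqref{energy}. Hence
\[
\int_0^tM(t')e^{-2\kappa t'}dt'\lesssim\theta^{L+1}.
\]
Now \eqref{ode} gives $|Q|_\infty\lesssim\theta^Le^{2\kappa t}\le\theta^4$. By continuity, $t_*>t_1$ and these bounds hold on $[0,t_1]$. On the characteristic $X$, \eqref{hor} and \eqref{ode} yield
\begin{equation}\label{t1}
\tilde Q_+(t_1,X(t_1))=-\gamma\theta^4(1+o(1)).
\end{equation}

On $[t_1,t_*]$, the forcing in \eqref{ode} is $O(\theta^{100})$. The sign of the quadratic term gives $\tilde Q_\pm\le C_0\kappa$. Let $n(t)=\max_\pm\sup_y(-\tilde Q_\pm)\ge0$. Using \eqref{ode} at a point where the maximum is attained, we get for almost every $t$
\[
\frac d{dt}\log(n+\kappa)\ge C_0^{-1}n-C_0\kappa .
\]
Since $n\le2B_0$ and $T-t_1=\ell/\kappa$, it follows that $\int_0^{t_*}|Q|_\infty\le C_0\ell$. By \eqref{energy}, $M(t_*)\le\theta^{L/5-C_0}$. The constant $C_0$ does not depend on $L$. We may therefore fix $L\ge8s$ so large that the first bound in \eqref{stop} is strictly improved.

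By \eqref{hor}, \eqref{ode} and \eqref{t1}, the function $n_*(t)=-\tilde Q_+(t,X(t))$ satisfies on $[t_1,t_*]$
\[
\dot n_*\ge\tfrac32\kappa n_*+C_0^{-1}n_*^2,\qquad n_*(t_1)\ge\tfrac12\gamma\theta^4 .
\]
A solution of these inequalities becomes infinite within a time $\frac{2\ell}{3\kappa}+O(1/\kappa)<T-t_1$. Hence $t_*<T$, and necessarily $|Q(t_*)|_\infty=B_0$.

Since $Q_\pm\le C_0\kappa$ and $q_\pm^b=O(\theta)$, we have $\min_\pm\inf q_\pm(t_*)<-B(1)$. By Lemma \ref{crit}, the lifespan lies between $t_1$ and $T+1$, and $|U|_\infty\lesssim\theta$ throughout. The continuation criterion then shows that $|U_x|_\infty$ is unbounded. This proves Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2}}

\subsection{Generic data}
It suffices to consider \eqref{sys}. Let $\mathcal O$ be the set of data whose solution satisfies, at some time and for some $A$,
\[
|U|_\infty<A,\qquad\min_\pm\inf q_\pm<-B(A).
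\]
This set is open, by continuous dependence, and its elements have finite lifespan by Lemma \ref{crit}. We show that each datum $U_0$ with a global solution $U$ lies in the closure of $\mathcal O$. The set of such data is then contained in $\overline{\mathcal O}\setminus\mathcal O$, which is nowhere dense.

Let $U^\theta$ be a solution given by Theorem \ref{T1}, with lifespan $T^\theta$ and with a datum as small as we wish in a prescribed Sobolev norm. Put $A=2+\sup_{[0,T^\theta]}|U|_\infty$. By \eqref{ric}, the slopes $q_\pm$ of $U^\theta$ are bounded above, so they are not bounded below. Choose $t<T^\theta$ at which one of them takes a value less than $-B(A)-1$.

The functions $U+U^\theta(\cdot,\cdot-n)$ are bounded in $C([0,t];H^3)$. They solve \eqref{sys} up to a residual which tends to $0$ in $C([0,t];H^2)$ as $n\to\infty$. By the usual energy estimate for differences, the exact solutions with the same data exist on $[0,t]$ for large $n$, and differ from them by $o(1)$ in $H^2$. Since $U(t)$ and $U_x(t)$ tend to zero at infinity, $U_0+U_0^\theta(\cdot-n)\in\mathcal O$ for large $n$. This proves (i).

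\subsection{The lower bound}
We return to \eqref{abcd} and use the decoupled KdV approximation, as in \cite{BCL}. Fix $\tau>0$. Since $a+b>0$, the equations
\[
\partial_tf_\pm\pm\tfrac12(a+b)\partial_x^3f_\pm\pm\tfrac32f_\pm\partial_xf_\pm=0,\qquad f_\pm(0)=\tfrac12(\eta_0\pm u_0),
\]
have global solutions in $H^\infty$ \cite{KPV2}. Put $R_\pm=f_\pm(\epsilon t,x\mp t)$, and insert $(\eta\pm u)/2=R_\pm$ in \eqref{abcd}. Up to $O(\epsilon^2)$, the residual in the equation for $R_\pm$ is $\epsilon\partial_x$ of a linear combination of $R_\mp^2$, $\partial_x^2R_\mp$ and $R_+R_-$.

Now $(\partial_t\pm\partial_x)R_\mp=\pm2\partial_xR_\mp+O(\epsilon)$. So we can remove these three terms by adding to $R_\pm$ suitable multiples of
\[
\epsilon R_\mp^2,\qquad\epsilon\partial_x^2R_\mp,\qquad\epsilon\partial_x\big(R_\pm\,\partial_x^{-1}P_{>\epsilon}R_\mp\big).
\]
In every $W^{k,\infty}$ one has $\partial_x^{-1}P_{>\epsilon}R_\mp=O(\epsilon^{-1/2})$ and $P_{\le\epsilon}R_\mp=O(\epsilon^{1/2})$. We obtain an approximate solution $U^a$ on $[0,\tau/\epsilon]$. In every Sobolev norm it is bounded, its residual is $O(\epsilon^{3/2})$, and $U^a(0)-U_0=O(\epsilon^{1/2})$.

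Let $(\zeta,\xi)=U-U^a$, and use the symmetrization of \cite{SX}:
\[
\mathcal E=\sum_{k\le2}\int\Big(|\partial_x^k\zeta|^2+\epsilon b|\partial_x^{k+1}\zeta|^2+(1+\epsilon\eta)|\partial_x^k\xi|^2+\epsilon|a|\,|\partial_x^{k+1}\xi|^2\Big)dx .
\]
As long as $\mathcal E\le1$, the quantities $\|U\|_2$, $\epsilon^{1/2}\|U\|_3$ and $|\eta_t|_\infty$ are bounded. In $\dot{\mathcal E}$ the linear terms cancel. The terms $\epsilon\eta\,\partial_x^{k+1}\xi\,\partial_x^k\zeta$ and $\epsilon\eta\,\partial_x^{k+1}\zeta\,\partial_x^k\xi$ combine into a derivative, and the transport terms are integrated by parts. This gives
\[
\dot{\mathcal E}\le C_\tau\big(\epsilon\,\mathcal E+\epsilon^{3/2}\mathcal E^{1/2}\big).
\]
Hence $\mathcal E\le C'_\tau\epsilon$ on $[0,\tau/\epsilon]$ when $\epsilon$ is small, and $T_\epsilon(U_0)>\tau/\epsilon$. Since $\tau$ is arbitrary, (ii) follows. \qed

\section{Concluding remarks}

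1. The bound $-a\le b/20$ is used only to get $\nu>0$ in Lemma \ref{coef}. The proof applies whenever $0<-a<b$ and $4z^3-6z^2-9z+3>0$. It does not cover the defocusing range. Nor does it cover the limiting system $a=0$, for which no finite wavenumber travels with the characteristics.

2. The soliton has to be tuned to the value of $\epsilon$. For this reason we obtain a finite lifespan for a dense set of values of $\epsilon$. We do not know whether a single smooth datum can break for all small $\epsilon$.

3. The singularity is a property of the model. It forms at wavelengths where \eqref{abcd} no longer approximates the water wave equations, and long after the time $1/\epsilon$ on which that approximation is justified.

\end{document}
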